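\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Rcal}{{\mathcal R}}
\newcommand{\Ccal}{{\mathcal C}}
\newcommand{\Hcal}{{\mathcal H}}
\newcommand{\Vcal}{{\mathcal V}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mom}[2]{\left[\!\!\left[#1\right]\!\!\right]_{#2}}

\begin{document}

\title[No-slip Navier--Stokes equations with gradient noise]{Suppression of blow-up by gradient Stratonovich noise for the 3D Navier--Stokes equations with no-slip boundary}
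\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 60H15, 60H50, 35Q30; Secondary: 35B44, 76M35}
\keywords{Stochastic Navier--Stokes equations, transport noise, no-slip boundary condition, regularization by noise, commutator estimate, Killing vector field.}

\begin{abstract}
We study the three-dimensional Navier--Stokes equations in a smooth bounded domain, with no-slip boundary condition and Stratonovich transport noise acting on the velocity. We prove local existence and uniqueness of regular solutions for noise of arbitrary intensity. For each ball of initial data in $H^1_0$, we exhibit six smooth, compactly supported noise fields for which the solution is global with probability arbitrarily close to one, although the noise leaves the energy balance unchanged. The proof adapts the commutator method of {[}Ciotir, T\"olle; J. Funct. Anal., 271 (2016){]} to Lie derivatives and the Stokes operator. We also show that the solutions have all derivatives of order below $3/2$, and in general no more. For stochastic Lie transport, $H^2$-solutions exist for all data exactly when the noise fields are Killing.
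\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the incompressible Navier--Stokes equations with noise of gradient type,
\begin{equation}\label{eq:NS}
\left\{\begin{aligned}
du&=[\Delta u-(u\cdot\nabla)u]\,dt-\nabla d\pi+\sum_{k=1}^N[(b_k\cdot\nabla)u+c_ku]\circ d\beta^k&&\text{in }\Ocal,\\
\div u&=0&&\text{in }\Ocal,\\
u&=0&&\text{on }\partial\Ocal,
\end{aligned}\right.
\end{equation}
with deterministic initial datum $u_0$. The domain $\Ocal\subset\R^3$ is bounded, connected and smooth, and the viscosity has been scaled to one. The $\beta^k$ are independent Brownian motions with respect to a filtration satisfying the usual conditions. The vector fields $b_k$ are divergence free and tangent to $\partial\Ocal$, and the $c_k$ are matrix fields. The choice $c_k=0$ gives \emph{transport noise} \cite{BCF,MR}, for which the energy balance is that of the deterministic equation. The choice $c_k=(Db_k)^T$ gives \emph{stochastic Lie transport} \cite{Holm}.

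Let $P$ be the Leray projection and $A$ the Stokes operator, and put
\[
B_kv:=P[(b_k\cdot\nabla)v+c_kv],\qquad \Acal:=A-\frac12\sum_kB_k^2,\qquad F(v):=P\div(v\otimes v).
\]
We understand \eqref{eq:NS} as the It\^o equation
\begin{equation}\label{eq:ito}
du+[\Acal u+F(u)]\,dt=\sum_kB_ku\,d\beta^k,\qquad u(0)=u_0.
\end{equation}

Weak martingale solutions in bounded domains go back to \cite{FG}. Local regular solutions were constructed on the whole space in \cite{MR} and on the torus in \cite{AV,GC}; see also the survey \cite{AVsurvey}. In bounded domains they are known for noise without derivatives \cite{GZ} and, in two dimensions, for gradient noise under Navier boundary conditions \cite{Goodair}. The papers \cite{GC,Goodair} point out that the no-slip condition obstructs the usual estimates. To our knowledge, local well-posedness of \eqref{eq:NS} has been open unless the gradient noise is small.

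A more ambitious question is whether such noise prevents blow-up. Flandoli and Luo \cite{FL}, building on the scaling limit of Galeati \cite{Galeati}, proved this with high probability on the torus for a noise that transports the \emph{vorticity} without stretching it. That noise does not preserve the kinetic energy. For transport of the \emph{velocity}, Agresti \cite{Agresti} obtained global solutions on the torus after adding a small hyperviscosity. In domains with boundary, enhanced dissipation has been studied for passive scalars \cite{FGLheat}. We know of no result that excludes blow-up for \eqref{eq:NS} with large data.

We answer both questions in the presence of a no-slip boundary.
\begin{itemize}
\item For noise of any intensity and every solenoidal $u_0\in H^1_0$, there is a maximal solution which is continuous in $H^1_0$. It is unique among all solutions satisfying the energy inequality (Theorem \ref{thm:local}).
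\item Our main result is Theorem \ref{thm:global}. For every $R$, six explicit shear flows of wavelength of order $\ell$, cut off near $\partial\Ocal$, make the solution global for any datum with $\|\nabla u_0\|\le R$, outside an event of probability $O(\ell^q)$ for every $q$.
\item The solution lies in $L^2_tH^s$ for all $s<3/2$, but for generic data not in $L^2_tH^{3/2}$, except for a rigid class of noises (Theorem \ref{thm:sharp}). So the existence question for analytically strong ($H^2$) solutions has a negative answer in dimension three.
\end{itemize}
In the second statement, $c_k=0$, the noise depends on $R$, and the exceptional probability is not shown to vanish. We claim nothing about the deterministic equation, and no priority for the periodic problem.

The starting point is an idea of Ciotir and T\"olle \cite{CT}, who treat singular scalar diffusions with Neumann boundary conditions. If the noise operator preserves the boundary condition and commutes with the Laplacian, then its unboundedness does not obstruct an a priori estimate in $L^\infty_tH^1\cap L^2_tH^2$. They obtain both properties from Killing fields; see \cite{Toelle} for weaker commutation conditions. Our operators $B_k$ have neither property. However, $B_k$ differs by an operator of order zero from the Lie derivative along $b_k$. The Lie derivative does preserve incompressibility and the no-slip condition. It commutes with $A$ up to a defect which vanishes for Killing fields and has size $\ell^{-1}$ for fields varying on the scale $\ell$. The estimate of \cite{CT} therefore survives on time intervals of length $\ell^2$, uniformly in $\ell$.

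On longer intervals, the It\^o correction acts as a large viscosity, as in \cite{Galeati,FL}. We borrow the cut-off of the nonlinearity from \cite{FL,FGLblowup} and the use of the mild formulation from \cite{FGLrates}. Combining a large-scale estimate with regularity below the scale of oscillation is the strategy of Avellaneda and Lin \cite{AL}, and the analogy between transport noise and homogenization was drawn in \cite{AgrestiRD}.

\subsection*{Discussion of the classical energy method}

Testing \eqref{eq:ito} with $Au$ requires $B_ku$ to vanish on $\partial\Ocal$. The field $(b_k\cdot\nabla)u$ does vanish there, but its Leray projection in general does not, even when $b_k$ has compact support. Compatibility conditions of this kind are familiar for scalar equations \cite{Flandoli,Krylov}. They restrict energy estimates in $L^\infty_tH^\theta\cap L^2_tH^{1+\theta}$ to $\theta<1/2$, whereas the three-dimensional nonlinearity calls for $\theta\ge1/2$. Theorem \ref{thm:sharp} shows that this gap cannot be closed. We gain the missing regularity from higher integrability in time instead.

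\subsection*{Organization of the paper}

Section \ref{sec:comm} contains the assumptions and the commutator estimate, and Section \ref{sec:sol} the notions of solution. Local well-posedness is proved in Section \ref{sec:local} and the absence of blow-up in Section \ref{sec:global}. The appendix treats the limit of regularity and its relation to Killing fields.

\subsection*{Notation}

The norm and inner product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$, and $(Db)_{ij}=\partial_jb^i$. Let $H$ be the space of divergence free fields in $L^2(\Ocal;\R^3)$ with zero normal trace, and let $U:=H^1\cap H$ and $V:=H^1_0\cap H$. For $\gamma\in\R$, let $X_\gamma$ be the Hilbert scale with norms $\|v\|_\gamma:=\|A^{\gamma/2}v\|$. Thus $X_1=V$, $\|v\|_1=\|\nabla v\|$ and $X_{-1}=V^*$. The projection onto the first $n$ eigenfunctions of $A$ is $P_n$.

We use the following facts \cite{Temam,FM}. The projection $P$ is bounded on $H^1$. For $0\le\gamma\le2$ we have $X_\gamma\subset H^\gamma$, and, with equivalent norms,
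\begin{equation}\label{eq:FM}
X_\gamma=H^\gamma\cap H\quad(0\le\gamma<\tfrac12),\qquad X_\gamma=H^\gamma\cap V\quad(1\le\gamma\le2).
\end{equation}
In particular $X_{3/4}\subset L^4$ and $X_{7/4}\subset W^{1,4}$. Note that $\|F(v)\|_{-1}\le\|v\|_{L^4}^2$.

For a random variable $\xi$ we write $\mom{\xi}{p}:=(\E|\xi|^p)^{1/p}$. All processes are progressively measurable. Norms of families $g=(g_k)$ are $\ell^2$-sums over $k$. BDG stands for the Burkholder--Davis--Gundy inequality.

\section{Assumptions and commutator estimates}\label{sec:comm}

We keep track of the length scale $\ell$ of the noise.

\begin{assumption}\label{ass}
The fields $b_k\in C^2(\overline\Ocal;\R^3)$ are divergence free and tangent to $\partial\Ocal$, and $c_k\in C^1(\overline\Ocal;\R^{3\times3})$. The numbers $\ell\in(0,1]$ and $\Lambda\ge1$ satisfy $\sum_km_k^2\le\Lambda$, where
\[
m_k:=\|b_k\|_\infty+\ell\big(\|Db_k\|_\infty+\|c_k\|_\infty\big)+\ell^2\big(\|D^2b_k\|_\infty+\|Dc_k\|_\infty\big).
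\]
\end{assumption}

For a given noise one can always take $\ell=1$. Throughout this section and Subsection \ref{sub:linear}, constants depend on $\Ocal$, $\Lambda$ and the exponents involved, but \emph{not on $\ell$}.

\begin{example}\label{ex:six}
Choose $\chi_\ell\in C_c^\infty(\Ocal)$ with $\chi_\ell=1$ where $\dist(\cdot,\partial\Ocal)\ge\ell$, and with $|D^r\chi_\ell|\le C\ell^{-r}$ for $0\le r\le3$. For $\kappa\ge1$ and the six pairs $k=(i,j)$ with $i\ne j$, put
\begin{equation}\label{eq:six}
b_k:=\curl\psi_k,\qquad\psi_k(x):=\sqrt\kappa\,\ell\,\chi_\ell(x)\cos(x_i/\ell)\,e_i\times e_j,\qquad c_k:=0.
\end{equation}
At distance more than $\ell$ from the boundary, $b_k$ is the shear flow $\sqrt\kappa\sin(x_i/\ell)e_j$. Assumption \ref{ass} holds with $\Lambda=C\kappa$.
\end{example}

Let $A_\ell:=A+\ell^{-2}$ and $|v|_\gamma:=\|A_\ell^{\gamma/2}v\|$. The inner product belonging to $|\cdot|_1$ is
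\[
(v,w)_1=(\nabla v,\nabla w)+\ell^{-2}(v,w),
\]
and we use it on all of $H^1$. Then $|Pw|_1\le C|w|_1$ for $w\in H^1$, and
\[
\|D^2v\|+\ell^{-1}\|\nabla v\|+\ell^{-2}\|v\|\le C|v|_2\qquad(v\in X_2).
\]
Since $b_k$ is tangent and divergence free,
\[
(B_kv,w)=(v,B_k^*w)\quad(v,w\in U),\qquad B_k^*w:=P[-(b_k\cdot\nabla)w+c_k^Tw].
\]
We define $B_k^2:V\to V^*$ by $\langle B_k^2v,w\rangle:=(B_kv,B_k^*w)$. For $v\in X_2$ this is the composition of $B_k$ with itself. Hence $\Acal$ maps $X_1$ to $X_{-1}$ and $X_2$ to $X_0$.

Introduce the Lie derivative and the remainder,
\[
L_kv:=(b_k\cdot\nabla)v-(Db_k)v,\qquad K_kv:=P(S_kv),\qquad S_k:=Db_k+c_k.
\]
By the next lemma, $L_k$ is the operator $B_k$ for the choice $c_k=-Db_k$, so the preceding definitions apply to it. Put $\Acal_0:=A-\frac12\sum_kL_k^2$ and $\Rcal:=\Acal_0-\Acal$.

\begin{lem}\label{lem:split}
Under Assumption \ref{ass}, the following hold.
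\begin{enumerate}
\item $L_k$ maps $U$ into $H$ and $X_2$ into $V$, and $B_k=L_k+K_k$ on $U$. Moreover, $\|B_kv\|+\|L_kv\|\le Cm_k|v|_1$ and $|L_kv|_1\le Cm_k|v|_2$.
\item $\|K_kv\|\le Cm_k\ell^{-1}\|v\|$. Moreover, $K_k$ is bounded from $V$ to $U$, and on $X_\theta$ for $0\le\theta<1/2$.
\item $|\Rcal v|_{\theta-1}\le C\ell^{-1}|v|_\theta$ for $0\le\theta\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $k$.

(1) For $v\in U$ and $q\in C^\infty(\overline\Ocal)$, integration by parts gives
\[
((b\cdot\nabla)v,\nabla q)=-\int_\Ocal\sum_{i,j}b^jv^i\partial_i\partial_jq\,dx=((Db)v,\nabla q).
\]
Hence $Lv\in H$, and $B=L+K$ follows. If $v\in X_2$, then $v$ and its tangential derivatives have zero trace, so $Lv\in V$. The bounds follow from the product rule.

(2) The first bound is immediate. With $K^*w:=P(S^Tw)$ we also have
\begin{equation}\label{eq:K1}
|Kw|_1+|K^*w|_1\le Cm\ell^{-1}|w|_1\qquad(w\in V).
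\end{equation}
By interpolation, $K$ maps $X_\theta$ to $H^\theta\cap H$, which is $X_\theta$ for $\theta<1/2$ by \eqref{eq:FM}.

(3) For $v,w\in V$,
\[
\langle(B^2-L^2)v,w\rangle=(Kv,L^*w)+(Bv,K^*w).
\]
Both $Kv$ and $K^*w$ lie in $U$. Thus the right-hand side equals $(Kv,L^*w)+(v,B^*K^*w)$, and it also equals $(LKv,w)+(KBv,w)$. By \eqref{eq:K1}, the first form gives the claim for $\theta=0$ and the second for $\theta=1$. Now interpolate.
\end{proof}

The following estimate replaces the exact commutation used in \cite{CT}.

\begin{lem}\label{lem:comm}
For $v\in X_2$ and $w\in V$, let $\Ccal_k(v,w):=(A_\ell v,L_kw)+(L_kv,w)_1$. Then
\[
|\Ccal_k(v,w)|\le Cm_k\ell^{-1}|v|_1|w|_1.
\]
If $b_k$ is a Killing field, that is, if $Db_k+(Db_k)^T=0$, then $\Ccal_k=0$.
\end{lem}

\begin{proof}
Both sides are continuous in $w\in V$, so let $w$ be smooth with compact support. Then $Lw\in V$ and $\Ccal(v,w)=(v,Lw)_1+(Lv,w)_1$. We have
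\[
\partial_jLv=(b\cdot\nabla)\partial_jv+(\partial_jb\cdot\nabla)v-(Db)\partial_jv-(\partial_jDb)v.
\]
The terms in which $b$ is not differentiated add up to the integral of $b\cdot\nabla(\nabla v:\nabla w+\ell^{-2}v\cdot w)$, which is zero. With $E:=Db+(Db)^T$, what remains is
\begin{align*}
\Ccal(v,w)=\int_\Ocal\Big\{&\sum_{i,j}E_{ij}\,\partial_iv\cdot\partial_jw-\sum_jE\partial_jv\cdot\partial_jw-\ell^{-2}Ev\cdot w\\
&-\sum_j\big[(\partial_jDb)v\cdot\partial_jw+(\partial_jDb)w\cdot\partial_jv\big]\Big\}\,dx.
\end{align*}
This gives the bound. A Killing field is affine, so in that case every term vanishes.
\end{proof}

\section{Leray solutions and regular solutions}\label{sec:sol}

\begin{defn}
Let $u_0\in V$ and let $\sigma$ be a bounded stopping time. A process $u$ is a \emph{Leray solution} on $[0,\sigma]$ if the following hold almost surely.
\begin{enumerate}
\item \emph{(Regularity)} The path $u$ is weakly continuous in $H$ and belongs to $L^2(0,\sigma;V)$.
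\item \emph{(Equation)} The integral form of \eqref{eq:ito} holds in $V^*$ for all $t\le\sigma$.
\item \emph{(Energy inequality)} For all $t\le\sigma$,
\begin{equation}\label{eq:energy}
\|u(t)\|^2\le\|u_0\|^2+\int_0^t\Big(\sum_k\|B_ku\|^2-2\langle\Acal u,u\rangle\Big)ds+2\sum_k\int_0^t(B_ku,u)\,d\beta^k.
\end{equation}
\end{enumerate}
It is a \emph{regular solution} if its paths lie in $C([0,\sigma];V)$.
\end{defn}

A process with paths in $C([0,\sigma];V)$ that satisfies (2) satisfies \eqref{eq:energy} with equality, by It\^o's formula \cite[Theorem 4.2.5]{PR} and localization. Note that
\begin{equation}\label{eq:coer0}
\begin{gathered}
\sum_k\|B_kv\|^2-2\langle\Acal v,v\rangle=-2\|\nabla v\|^2+\sum_k\big(B_kv,(c_k+c_k^T)v\big),\\
(B_kv,v)=(c_kv,v).
\end{gathered}
\end{equation}
So for $c_k=0$, regular solutions obey the deterministic law $\|u(t)\|^2+2\int_0^t\|\nabla u\|^2ds=\|u_0\|^2$.

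\section{Local existence and uniqueness}\label{sec:local}

\subsection{A priori estimates}\label{sub:linear}

We begin with a standard variational estimate.

\begin{lem}\label{lem:var}
Let $\Vcal\subset\Hcal\subset\Vcal^*$ be a Gelfand triple of separable Hilbert spaces. Let $M:\Vcal\to\Vcal^*$ and $G_k:\Vcal\to\Hcal$ be bounded and linear, with
\begin{gather*}
\sum_k\|G_kv\|_\Hcal^2\le C_0\|v\|_\Vcal^2,\qquad\sum_k(G_kv,v)_\Hcal^2\le\mu\|v\|_\Hcal^4,\\
\sum_k\|G_kv\|_\Hcal^2-2\langle Mv,v\rangle\le-\|v\|_\Vcal^2+\mu\|v\|_\Hcal^2.
\end{gather*}
Let $p\ge2$ and $I=[s,s']$. For data for which the right-hand side below is finite, the equation $dv+Mv\,dt=f\,dt+\sum_k(G_kv+g_k)\,d\beta^k$ has a unique solution in $C(I;\Hcal)\cap L^2(I;\Vcal)$, and
\[
\mom{\sup_I\|v\|_\Hcal+\|v\|_{L^2(I;\Vcal)}}{p}\le C\mom{\|v(s)\|_\Hcal+\|f\|_{L^2(I;\Vcal^*)}+\|g\|_{L^2(I;\Hcal)}}{p}.
\]
The constant depends only on $p$, $C_0$ and an upper bound for $\mu|I|$.
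\end{lem}

\begin{proof}
Existence and uniqueness follow from \cite[Theorem 4.2.4]{PR}. It\^o's formula and Young's inequality give
\[
d\|v\|_\Hcal^2+\tfrac12\|v\|_\Vcal^2\,dt\le\big(\mu\|v\|_\Hcal^2+C\|f\|_{\Vcal^*}^2+C\|g\|_\Hcal^2\big)\,dt+dY,
\]
where $Y$ is a local martingale with $d\langle Y\rangle\le8\|v\|_\Hcal^2(\mu\|v\|_\Hcal^2+\|g\|_\Hcal^2)\,dt$. Localize and apply BDG in $L^{p/2}(\Omega)$. Absorb $\sup\|v\|_\Hcal$ by Young's inequality and conclude by Gronwall's lemma.
\end{proof}

Our reference equation is driven by the Lie derivatives:
\begin{equation}\label{eq:ref}
dv+\Acal_0v\,dt=f\,dt+\sum_k(L_kv+g_k)\,d\beta^k\qquad\text{on }I=[s,s'],\quad|I|\le2\ell^2.
\end{equation}

\begin{prop}\label{prop:energy}
Let $p\ge2$ and $0\le\theta\le\gamma\le1$. Equation \eqref{eq:ref} is uniquely solvable in the triple $V\subset H\subset V^*$, and
\begin{multline}\label{eq:theta}
\mom{\sup_I|v|_\theta+\Big(\int_I|v|_{\theta+1}^2\,dt\Big)^{1/2}}{p}\\
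\le C\mom{|v(s)|_\theta+\Big(\int_I|f|_{\theta-1}^2+|g|_\theta^2\,dt\Big)^{1/2}}{p}.
\end{multline}
If the right-hand side is finite, the paths are continuous in $X_\theta$. If moreover $f=g=0$ and $0<h\le|I|$, they are continuous in $V$ on $[s+h,s']$, and
\begin{equation}\label{eq:smooth}
\mom{\sup_{[s+h,s']}|v|_\gamma}{p}\le Ch^{-(\gamma-\theta)/2}\mom{|v(s)|_\theta}{p}.
\end{equation}
\end{prop}

\begin{proof}
For $\theta=0$, Lemma \ref{lem:var} applies with $\mu=C\ell^{-2}$, by \eqref{eq:coer0} with $c_k=-Db_k$.

For $\theta=1$, use the triple $X_2\subset X_1\subset X_0$ with the norms $|\cdot|_\gamma$ and the pairing $(f,A_\ell v)$. The noise maps $X_2$ into $X_1$ by Lemma \ref{lem:split}. By Lemma \ref{lem:comm},
\begin{align*}
\sum_k|L_kv|_1^2-2(\Acal_0v,A_\ell v)&=-2|v|_2^2+2\ell^{-2}|v|_1^2+\sum_k\Ccal_k(v,L_kv)\\
&\le-|v|_2^2+C\ell^{-2}|v|_1^2.
\end{align*}
Also $2(L_kv,v)_1=\Ccal_k(v,v)$. So Lemma \ref{lem:var} applies again with $\mu=C\ell^{-2}$. By uniqueness, the solution is the one obtained for $\theta=0$.

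For $0<\theta<1$, let $\mathcal S$ be the complexified solution operator. Apply the three lines theorem to $\zeta\mapsto A_\ell^{\zeta/2}\mathcal SA_\ell^{-\zeta/2}$ on $0\le\operatorname{Re}\zeta\le1$, acting on data with values in the range of $P_n$. Powers of $A_\ell$ preserve progressive measurability, and imaginary powers are isometries. This gives \eqref{eq:theta} for such data. The general case and the continuity follow as $n\to\infty$.

Now let $f=g=0$ and $\varphi(t):=\min\{1,(t-s)/h\}$. The process $\varphi v$ solves \eqref{eq:ref} with zero initial value and forcing $\varphi'v$, and $\int_I\|\varphi'v\|^2\le h^{-1}\sup_I\|v\|^2$. Hence \eqref{eq:theta} gives \eqref{eq:smooth} for $(\theta,\gamma)=(0,1)$, and H\"older's inequality gives it for $\theta=0$ and all $\gamma$. For general $\theta$, split $v(s)=v'+v''$ at the spectral value $1/h$ of $A_\ell$. Then
\[
|v'|_\gamma\le h^{-(\gamma-\theta)/2}|v(s)|_\theta,\qquad|v''|_0\le h^{\theta/2}|v(s)|_\theta.
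\]
Apply \eqref{eq:theta} at level $\gamma$ to the first part and the case $\theta=0$ to the second.
\end{proof}

The next estimate plays the role of the factorization inequality of \cite{DKZ}. The propagator of \eqref{eq:ref} is random, so Duhamel's formula would involve anticipating integrals. We avoid them by decomposing the forcing in time.

\begin{prop}\label{prop:max}
Let $0\le\theta\le\gamma\le1$ and suppose that $\delta:=\frac12-\frac1p-\frac{\gamma-\theta}2>0$. Put $\Phi:=|f|_{\theta-1}+|g|_\theta$, and assume $\Phi\in L^p(\Omega\times I)$. Then the solution of \eqref{eq:ref} with $v(s)=0$ has continuous paths in $X_\gamma$, and
\begin{equation}\label{eq:max}
\mom{\sup_I|v|_\gamma}{p}\le C|I|^\delta\,\|\Phi\|_{L^p(\Omega\times I)}.
\end{equation}
\end{prop}

\begin{proof}
Take $s=0$, and divide $I$ into intervals $J=(a,a+h_j]$ of length $h_j:=2^{-j}|I|$. Let $v^J$ be the solution with forcing $1_J(f,g)$ and zero initial value. Put
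\[
\xi_J:=\sup_{t\in I,\ t\ge a+2h_j}|v^J(t)|_\gamma,\qquad\xi_j:=\max_{|J|=h_j}\xi_J,
\]
with $\sup\emptyset=0$. Apply \eqref{eq:theta} and H\"older's inequality on $J$, and \eqref{eq:smooth} afterwards. This gives $\E\xi_J^p\le Ch_j^{p\delta}\,\E\int_J\Phi^p\,dt$. Summing over $J$, we obtain
\begin{equation}\label{eq:xi}
\mom{\xi_j}{p}\le Ch_j^\delta\,\|\Phi\|_{L^p(\Omega\times I)}.
\end{equation}

Let $v_j(t)$ be the sum of the $v^J(t)$ over those $J$ of length $h_j$ for which $a+2h_j\le t$. Then $v_0=0$. These intervals fill $(0,r_j]$ for some $r_j\ge0$ with $r_j>t-2h_j$, and $0\le r_{j+1}-r_j<3h_{j+1}$. By linearity, $v_{j+1}(t)-v_j(t)$ is therefore a sum of at most two of the terms that make up $v_{j+1}(t)$. Hence $\sup_I|v_{j+1}-v_j|_\gamma\le2\xi_{j+1}$.

By \eqref{eq:xi}, $v_j$ converges almost surely, uniformly in $X_\gamma$, to a limit that satisfies \eqref{eq:max}. Each $v_j$ is continuous except for finitely many jumps of size at most $\xi_j$, so the limit is continuous. For fixed $t$, the difference $v(t)-v_j(t)$ is produced by the forcing on $(r_j,t]$. It tends to zero in $L^p(\Omega;H)$ by \eqref{eq:theta}. Thus the limit is $v$.
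\end{proof}

\subsection{Existence}

\begin{thm}\label{thm:local}
Let Assumption \ref{ass} hold and let $u_0\in V$. There are a stopping time $\tau>0$ and a process $u$ on $[0,\tau)$ with the following properties.
\begin{enumerate}
\item There are bounded stopping times $\sigma_m<\tau$, increasing to $\tau$, such that $u$ is a regular solution on each $[0,\sigma_m]$.
\item Almost surely, $u\in L^2_{\mathrm{loc}}([0,\tau);H^s)$ for every $s<3/2$.
\item Almost surely on $\{\tau<\infty\}$, $\limsup_{t\uparrow\tau}\|u(t)\|_{L^4}=\infty$.
\item Every Leray solution on an interval $[0,\sigma]$ with datum $u_0$ coincides with $u$ on $[0,\sigma]\cap[0,\tau)$.
\end{enumerate}
\end{thm}

\begin{proof}
Here we take $\ell=1$, so that $|\cdot|_\gamma$ and $\|\cdot\|_\gamma$ are equivalent. Let $\rho:[0,\infty)\to(0,\infty)$ be bounded and continuous. Put
\[
F_\rho(t,v):=F\big(\min\{1,\rho(t)/\|v\|_{L^4}\}\,v\big)
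\]
and consider the truncated equation
\begin{equation}\label{eq:trunc}
du+[\Acal u+F_\rho(t,u)]\,dt=\sum_kB_ku\,d\beta^k,\qquad u(0)=u_0.
\end{equation}
It is equation \eqref{eq:ref} with
\begin{equation}\label{eq:data}
f=\Rcal u-F_\rho(t,u),\qquad g_k=K_ku.
\end{equation}

\emph{Step I (the truncated equation):}
The radial retraction onto a ball of a normed space is $2$-Lipschitz. Hence
\begin{equation}\label{eq:Flip}
\|F_\rho(t,v)\|_{-1}\le\rho(t)^2,\qquad\|F_\rho(t,v)-F_\rho(t,w)\|_{-1}\le4\rho(t)\|v-w\|_{L^4}.
\end{equation}
Together with Lemma \ref{lem:split}, this shows that $u\mapsto(f,g)$ is globally Lipschitz from $X_{3/4}$ to $X_{-1}\times H^N$.

Let $p>8$ and fix an initial value in $L^p(\Omega;X_{3/4})$. Consider the map that sends $u$ to the solution of \eqref{eq:ref} with data \eqref{eq:data}. By \eqref{eq:theta} with $\theta=3/4$ and \eqref{eq:max} with $(\theta,\gamma)=(0,3/4)$, it acts on the adapted elements of $L^p(\Omega;C(I;X_{3/4}))$ with Lipschitz constant $C|I|^{1/8}$. It is thus a contraction on intervals of a fixed small length. Iterating, we obtain a global solution of \eqref{eq:trunc}. By uniqueness of the fixed point, it does not depend on $p$.

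\emph{Step II (regularity):}
For $y\in H\cap L^4$, the map $v\mapsto P(y\cdot\nabla)v$ has norm at most $C\|y\|_{L^4}$ from $X_{3/4}$ to $X_{-1}$ and from $X_{7/4}$ to $X_0$. By interpolation,
\begin{equation}\label{eq:Ftheta}
\|F_\rho(t,v)\|_{\theta-1}\le C\rho(t)\|v\|_{\theta+3/4}\qquad(0\le\theta\le1).
\end{equation}
By Lemma \ref{lem:split}, the data \eqref{eq:data} therefore satisfy
\begin{equation}\label{eq:boot}
\|f\|_{\theta-1}+\|g\|_\theta\le C\|u\|_{\theta+3/4}\qquad(0\le\theta<\tfrac12).
\end{equation}
Let $p>16$. On successive unit intervals, write $u$ as the homogeneous solution of \eqref{eq:ref} plus the forced one. The first is controlled by \eqref{eq:theta}. To the second, apply Proposition \ref{prop:max} with $(\theta,\gamma)=(0,\frac78)$, and then with $(\theta,\gamma)=(\frac18,1)$. This gives
\begin{equation}\label{eq:CV}
u\in L^p(\Omega;C([0,T];V))\qquad\text{for all }p,T<\infty.
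\end{equation}
Now \eqref{eq:theta} and \eqref{eq:boot} with $\theta=\frac14$ give $u\in L^2(\Omega\times(0,T);X_{5/4})$. A second application gives $u\in L^2(\Omega\times(0,T);X_{1+\theta})$ for every $\theta<\frac12$.

\emph{Step III (the maximal solution):}
For integers $m>\|u_0\|_{L^4}$, let $u^m$ solve \eqref{eq:trunc} with $\rho\equiv m$. Put
\[
\tau_m:=\inf\{t:\|u^m(t)\|_{L^4}\ge m\},\qquad\sigma_m:=\tau_m\wedge m.
\]
Then $\sigma_m>0$, and $u^m$ is a regular solution on $[0,\sigma_m]$. By the uniqueness proved independently below, $u^m=u^{m+1}$ on $[0,\tau_m\wedge\tau_{m+1})$. By continuity, $\sigma_m<\sigma_{m+1}$. Put $\tau:=\lim\sigma_m$ and $u:=u^m$ on $[0,\sigma_m]$. Then (1) and (2) hold. If $\tau<\infty$, then $\|u(\sigma_m)\|_{L^4}=m$ for large $m$, which gives (3).
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:local} (continued)]
We use the classical weak--strong argument \cite{Serrin}. Let $u$ be a regular solution and $w$ a Leray solution on $[0,\sigma]$, with the same datum. Put $e:=w-u$. We show that $e=0$, which implies (4).

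Since $\|w\|_{L^4}^2\le C\|w\|^{1/2}\|w\|_1^{3/2}$, the drift of $w$ lies in $L^{4/3}(0,\sigma;V^*)$. Apply the product rule to $(P_nu,P_nw)$. We may let $n\to\infty$, because $P_nu\to u$ in $C([0,\sigma];V)$ and $P_nw\to w$ in $L^2(0,\sigma;V)$. Subtract twice the resulting identity from the sum of the inequalities \eqref{eq:energy} for $u$ and $w$. Since
\[
\langle F(w),u\rangle+\langle F(u),w\rangle=((e\cdot\nabla)e,u),
\]
we obtain
\begin{align*}
\|e(t)\|^2\le{}&\int_0^t\Big(\sum_k\|B_ke\|^2-2\langle\Acal e,e\rangle+2((e\cdot\nabla)e,u)\Big)ds\\
&+2\sum_k\int_0^t(c_ke,e)\,d\beta^k.
\end{align*}
We have $|((e\cdot\nabla)e,u)|\le C\|u\|_{L^4}\|e\|^{1/4}\|e\|_1^{7/4}$. By \eqref{eq:coer0} and Young's inequality, the first integrand is at most $C(1+\|u\|_{L^4}^8)\|e\|^2$. Stop when $\|u\|_{L^4}$ or $\int_0^t\|e\|^4ds$ reaches a given level, and take expectations. Gronwall's lemma gives $e=0$.
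\end{proof}

\section{Suppression of blow-up}\label{sec:global}

\begin{thm}\label{thm:global}
There is a constant $C_*$, depending only on $\Ocal$, with the following property. Let $R\ge1$, $\kappa\ge C_*R^2$ and $q\ge1$. Then there are $\ell_0>0$ and $C<\infty$ such that, for all $\ell\le\ell_0$ and all $u_0\in V$ with $\|\nabla u_0\|\le R$, the solution of \eqref{eq:NS} with the six noise fields \eqref{eq:six} satisfies
\[
\P\big(\tau=\infty\ \text{ and }\ \|u(t)\|_{L^4}\le C_*Re^{-2t}\ \text{ for all }t\ge0\big)\ge1-C\ell^q.
\]
\end{thm}

By Theorem \ref{thm:local}, on this event $u$ is continuous in $H^1_0$ for all times, and every Leray solution with datum $u_0$ equals $u$.

\begin{proof}
Since $c_k=0$, we have $B_k^*=-B_k$. So $\Acal$ is the self-adjoint operator associated with the form
\[
a(v,w):=(\nabla v,\nabla w)+\frac12\sum_k(B_kv,B_kw)\qquad(v,w\in V).
\]
It has compact resolvent. Let $\lambda$ be its lowest eigenvalue. We have
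\begin{equation}\label{eq:form}
\|v\|_1^2\le a(v,v)\le C\kappa\|v\|_1^2,\qquad\text{and hence}\qquad\|\Acal^{-1/2}f\|\le\|f\|_{-1}.
\end{equation}
In Steps I and II, constants depend only on $\Ocal$.

\emph{Step I (two properties of the noise):}
First, the noise is small in $V^*$. For $v,w\in V$, integration by parts gives
\[
(B_kv,w)=\sum_m\int_\Ocal\psi_k\cdot(\nabla w^m\times\nabla v^m)\,dx.
\]
Therefore
\begin{equation}\label{eq:small}
\sum_k\|B_kv\|_{-1}^2\le C\kappa\ell^2\|v\|_1^2.
\end{equation}

Second, the It\^o correction is strongly dissipative. We claim that for $\ell\le\ell_0(\kappa)$,
\begin{equation}\label{eq:eddy}
\|v\|_{6/7}^2\le C\kappa^{-1}a(v,v)\qquad(v\in V).
\end{equation}
To see this, let $\ell\to0$ along a sequence and suppose that $v_\ell\rightharpoonup v$ in $V$. Fix $k=(i,j)$, an index $m\ne i$, and $\varphi\in C_c^\infty(\Ocal)$. The field
\[
w_\ell:=\curl\big(\ell\varphi\cos(x_i/\ell)\,e_i\times e_m\big)=\varphi\sin(x_i/\ell)\,e_m+O(\ell)
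\]
lies in $H$, and $\|w_\ell\|^2\to\frac12\|\varphi\|^2$. Since $j\ne i$, integration by parts in $x_j$ does not affect the oscillating factor. As $v_\ell\to v$ strongly in $L^2$, we get
\[
(B_kv_\ell,w_\ell)=-\sqrt\kappa\int_\Ocal\sin^2(x_i/\ell)\,v_\ell^m\,\partial_j\varphi\,dx+o(1)\longrightarrow\frac{\sqrt\kappa}2\int_\Ocal\varphi\,\partial_jv^m\,dx.
\]
Hence $\liminf\|B_kv_\ell\|^2\ge\frac\kappa2\|\partial_jv^m\|^2$. Average over the two values of $m$ and sum over $k$. Every pair $(j,m)$ occurs, so
\[
\liminf a(v_\ell,v_\ell)\ge\frac\kappa8\|v\|_1^2.
\]
Let $C'$ satisfy $\|v\|_{6/7}^2\le C'\|v\|_1^2$. If \eqref{eq:eddy} failed with $C=9C'$ along a sequence $\ell\to0$, there would be $v_\ell$ with $\|v_\ell\|_{6/7}=1$ and $a(v_\ell,v_\ell)<\kappa/(9C')$. By \eqref{eq:form}, a subsequence converges weakly in $V$ and strongly in $X_{6/7}$. Its limit satisfies $1\le C'\|v\|_1^2\le8/9$, a contradiction.

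From \eqref{eq:eddy} we obtain $\lambda\ge\kappa/C$, and we take $C_*$ so large that $\lambda\ge16$. We also obtain
\begin{equation}\label{eq:L4}
\|v\|_{L^4}\le C\|v\|^{1/8}\|v\|_{6/7}^{7/8}\le C\kappa^{-7/16}\|v\|^{1/8}a(v,v)^{7/16}.
\end{equation}

\emph{Step II (the averaged motion):}
Let $\tilde u$ be the global solution of \eqref{eq:trunc} with $\rho(t)=\rho_0e^{-2t}$, where $\rho_0$ will be chosen shortly. Put $f(t):=-F_\rho(t,\tilde u(t))$, so that $\|f(t)\|_{-1}\le\rho_0^2e^{-4t}$ by \eqref{eq:Flip}. Write
\[
\tilde u=v+z,\qquad v(t):=e^{-t\Acal}u_0+\int_0^te^{-(t-s)\Acal}f(s)\,ds.
\]
The spectral theorem, \eqref{eq:form} and \eqref{eq:L4} give
\[
\|e^{-t\Acal}u_0\|_{L^4}\le Ce^{-\lambda t}R,\qquad\|e^{-t\Acal}f\|_{L^4}\le C\kappa^{-7/16}t^{-15/16}e^{-\lambda t/2}\|f\|_{-1}.
\]
Since $\lambda/2-4\ge\lambda/4$, we have $\int_0^\infty t^{-15/16}e^{-(\lambda/2-4)t}dt\le C\kappa^{-1/16}$. Therefore
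\[
\|v(t)\|_{L^4}\le C_1e^{-4t}\big(R+\kappa^{-1/2}\rho_0^2\big).
\]
Choose $\rho_0:=4C_1R$, and enlarge $C_*$ so that $C_*\ge4C_1$ and $C_1\kappa^{-1/2}\rho_0\le1/4$. Then, almost surely,
\begin{equation}\label{eq:vL4}
\|v(t)\|_{L^4}\le\tfrac12\rho(t)\qquad(t\ge0).
\end{equation}

Put $p:=\max\{40,10q\}$. From now on, constants may depend on $R$, $\kappa$ and $p$, but not on $\ell$ or $u_0$.

We use de Simon's theorem \cite{deSimon}. If $M$ is a nonnegative self-adjoint operator on a Hilbert space, and $y'+My=\phi$ with $y(0)=0$, then $\|My\|_{L^p(0,\infty)}\le C_p\|\phi\|_{L^p(0,\infty)}$. Apply it pathwise on $V^*$, normed by $\|\Acal^{-1/2}\cdot\|$, with $M=\Acal-3\ge\Acal/2$ and $\phi=e^{3t}f$. Adding the term $e^{-t\Acal}u_0$, we find that almost surely
\begin{equation}\label{eq:vLp}
\int_0^\infty\big(e^{3t}\|v(t)\|_1\big)^p\,dt\le C.
\end{equation}

\emph{Step III (the fluctuation in $L^2$):}
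The remainder solves
\begin{equation}\label{eq:z}
dz+\Acal z\,dt=\sum_k(B_kz+B_kv)\,d\beta^k,\qquad z(0)=0.
\end{equation}
We claim that for small $\ell$,
\begin{equation}\label{eq:zL2}
\mom{\|z(t)\|}{p}\le C\ell^{9/10}e^{-3t}\qquad(t\ge0).
\end{equation}
Fix $T<\infty$ and put
\begin{gather*}
h:=\ell^{19/10},\qquad\eta:=h^{1/2-1/p}\le\ell^{9/10},\qquad I_t:=[(t-h)_+,t],\\
W:=\sup_{t\le T}e^{3t}\mom{\|z(t)\|}{p}.
\end{gather*}
By \eqref{eq:CV} and \eqref{eq:vL4}, $W$ is finite. All times below lie in $[0,T]$, and no constant depends on $T$.

By \eqref{eq:vLp} and H\"older's inequality,
\begin{equation}\label{eq:vloc}
\int_{I_t}\|v\|_1^2\,ds\le Ce^{-6t}\eta^2.
\end{equation}
By \eqref{eq:coer0}, Lemma \ref{lem:var} applies to \eqref{eq:z} with the norm $\|\cdot\|_1$ on $V$ and with $\mu=0$. It yields
\begin{equation}\label{eq:zloc}
\mom{\sup_{I_t}\|z\|+\Big(\int_{I_t}\|z\|_1^2+\|\tilde u\|_1^2\,ds\Big)^{1/2}}{p}\le Ce^{-3t}(W+\eta).
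\end{equation}
For $t\le h$ the same bound holds without $W$, because $z(0)=0$.

Let $n\ge1$ be a constant to be chosen, and let $\Pi$ be the spectral projection of $\Acal$ onto $[0,n/h]$. The high modes satisfy $\|(1-\Pi)z\|^2\le C(h/n)\|z\|_1^2$. The low modes are given by
\[
\Pi z(t)=\sum_k\int_0^te^{-(t-s)\Acal}\Pi B_k\tilde u(s)\,d\beta^k(s).
\]
By the spectral theorem and \eqref{eq:form},
\[
\|e^{-r\Acal}\Pi g\|^2\le\min\{n/h,1/r\}\,e^{-\lambda r}\|g\|_{-1}^2.
\]
Apply BDG and \eqref{eq:small}, cover $[0,t]$ by the intervals $I_{t-jh}$, and use \eqref{eq:zloc} on each of them. Since $\lambda\ge16$,
\begin{align*}
\mom{\|\Pi z(t)\|}{p}^2&\le C\ell^2\sum_{0\le j<t/h}\frac{n\,e^{-\lambda jh}}{(j+1)h}\,e^{-6(t-jh)}(W+\eta)^2\\
&\le Cn\,\frac{\ell^2}h\log\frac2h\;e^{-6t}(W+\eta)^2.
\end{align*}
We combine low and high modes by Minkowski's inequality and \eqref{eq:zloc}. For $t\ge h$ this gives
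\begin{equation}\label{eq:avg}
\mom{\frac1h\int_{I_t}\|z\|^2ds}{p/2}\le C\varepsilon\,e^{-6t}(W+\eta)^2,\qquad\varepsilon:=\frac1n+n\,\ell^{1/10}\log\frac2h,
\end{equation}
with $C$ independent of $n$.

To pass from time averages to fixed times, apply It\^o's formula to \eqref{eq:z}:
\begin{align*}
d\|z\|^2&=\Big(-2\|z\|_1^2+\sum_k\big[2(B_kz,B_kv)+\|B_kv\|^2\big]\Big)dt+dY\\
&\le C\|v\|_1^2\,dt+dY,\qquad\text{where }dY:=2\sum_k(z,B_kv)\,d\beta^k.
\end{align*}
Integrate from $s$ to $t$ and average over $s\in I_t$. For $t\ge h$ we get
\[
\|z(t)\|^2\le\frac1h\int_{I_t}\|z\|^2ds+C\int_{I_t}\|v\|_1^2ds+\sup_{s\in I_t}|Y(t)-Y(s)|.
\]
By BDG, \eqref{eq:vloc} and \eqref{eq:zloc}, the last term has $L^{p/2}(\Omega)$-norm at most $Ce^{-6t}(W+\eta)\eta$. Together with \eqref{eq:avg} and the bound for $t\le h$, this gives
\[
W^2\le C\varepsilon(W+\eta)^2+C(W+\eta)\eta.
\]
Choose first $n$ large and then $\ell_0$ small, so that $C\varepsilon\le1/8$. Then $W\le C\eta$. Letting $T\to\infty$ proves \eqref{eq:zL2}.

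\emph{Step IV (the fluctuation in $L^4$):}
Here we use the commutator estimate at the scale $\ell$ of the noise. Assumption \ref{ass} holds with $\Lambda=C\kappa$, so the constants of Subsection \ref{sub:linear} are independent of $\ell$. On $I=[s,s+2\ell^2]$, equation \eqref{eq:z} is equation \eqref{eq:ref} with drift forcing $\Rcal z$ and noise forcing $K_kz+B_kv$. By Lemma \ref{lem:split},
\[
\Phi:=|\Rcal z|_{-1}+\Big(\sum_k\|K_kz+B_kv\|^2\Big)^{1/2}\le C\ell^{-1}\|z\|+C\|v\|_1.
\]
So \eqref{eq:zL2} and \eqref{eq:vLp} give
\[
\|\Phi\|_{L^p(\Omega\times I)}\le Ce^{-3s}\big(\ell^{-1/10+2/p}+1\big).
\]
Apply \eqref{eq:smooth} to the contribution of $z(s)$ and \eqref{eq:max} to the contribution of the forcing, both with $(\theta,\gamma)=(0,\frac34)$. Since $\|z\|_{L^4}\le C|z|_{3/4}$ and $p\ge40$,
\begin{align*}
\mom{\sup_{[s+\ell^2,s+2\ell^2]}\|z\|_{L^4}}{p}&\le C\ell^{-3/4}\mom{\|z(s)\|}{p}+C\ell^{1/4-2/p}\|\Phi\|_{L^p(\Omega\times I)}\\
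&\le C\ell^{3/20}e^{-3s}.
\end{align*}
The same bound holds on $[0,\ell^2]$, because $z(0)=0$. Summing $p$-th powers over the intervals $[j\ell^2,(j+1)\ell^2]$, we arrive at
\begin{equation}\label{eq:zL4}
\E\sup_{t\ge0}\big(e^{2t}\|z(t)\|_{L^4}\big)^p\le C\ell^{3p/20}\sum_{j\ge0}e^{-pj\ell^2}\le C\ell^{3p/20-2}\le C\ell^q.
\end{equation}

\emph{Step V (removal of the truncation):}
Let $\sigma:=\inf\{t:\|\tilde u(t)\|_{L^4}\ge\rho(t)\}$. By \eqref{eq:vL4}, \eqref{eq:zL4} and Chebyshev's inequality, $\P(\sigma<\infty)\le C\ell^q$. For every $T$, the process $\tilde u$ is a regular solution of \eqref{eq:ito} on $[0,\sigma\wedge T]$. By Theorem \ref{thm:local} (4), $u=\tilde u$ on $[0,\sigma\wedge\tau)$. On $\{\sigma=\infty\}$ we thus have $\|u(t)\|_{L^4}\le\rho_0e^{-2t}$ for all $t<\tau$, and Theorem \ref{thm:local} (3) forces $\tau=\infty$.
\end{proof}

\appendix

\section{Killing fields and the limit of regularity}

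By Lemma \ref{lem:split}, the set
\[
V_0:=\{v\in V:K_kv\in V\text{ for all }k\}
\]
is a closed subspace of $V$. If it is proper, its complement is open and dense.

\begin{thm}\label{thm:sharp}
Let $(u,\tau)$ be the solution of Theorem \ref{thm:local}.
\begin{enumerate}
\item If $u_0\notin V_0$, then almost surely $\int_0^t\|u\|_{H^{3/2}}^2\,ds=\infty$ for all $t\in(0,\tau)$.
\item We have $V_0=V$ if and only if every $S_k=Db_k+c_k$ is a constant multiple of the identity. In that case $u\in L^2_{\mathrm{loc}}([0,\tau);H^2)$ almost surely.
\end{enumerate}
For stochastic Lie transport, $V_0=V$ if and only if all $b_k$ are Killing fields. For transport noise, $V_0=V$ if and only if all $b_k$ vanish.
\end{thm}

\begin{proof}
(1) Let $w:=u^m$ be the truncated solution from the proof of Theorem \ref{thm:local}, and let
\[
\sigma:=m\wedge\inf\Big\{t:\int_0^t\|w\|_{3/2}^2\,ds>m\Big\}.
\]
By \eqref{eq:FM}, it suffices to show that $\sigma=0$ almost surely for every $m$. It\^o's formula for $\|P_nw\|_{1/2}^2$ gives
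\[
\sum_k\E\int_0^\sigma\|P_nB_kw\|_{1/2}^2\,ds\le\E\|w(\sigma)\|_{1/2}^2+2\,\E\int_0^\sigma\|w\|_{3/2}\|\Acal w+F_\rho(w)\|_{-1/2}\,ds.
\]
By interpolation, $\Acal$ maps $X_{3/2}$ to $X_{-1/2}$. So the right-hand side is finite, by \eqref{eq:Ftheta} and \eqref{eq:CV}. Hence $B_kw(t)\in X_{1/2}$ for almost every $t<\sigma$. Also by interpolation, $L_k$ maps $X_{3/2}$ to $X_{1/2}$. Therefore $K_kw(t)\in X_{1/2}\cap H^1$ for almost every $t<\sigma$.

Interpolating Hardy's inequality on $V$ with the identity on $H$ shows that every $y\in X_{1/2}$ satisfies
\[
\int_\Ocal\frac{|y|^2}{\dist(x,\partial\Ocal)}\,dx<\infty.
\]
If also $y\in H^1$, then the $L^2$-norm of $y$ on the surface at distance $r$ from $\partial\Ocal$ is continuous at $r=0$. The trace of $y$ must then vanish. Thus $w(t)\in V_0$ for almost every $t<\sigma$. Since $w$ is continuous in $V$, $\P(\sigma>0)>0$ would imply $u_0\in V_0$.

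(2) If every $S_k$ is a constant multiple of the identity, then so is $K_k$. Hence $V_0=V$, and \eqref{eq:boot} holds for all $\theta\le1$. The iteration in Step II of the proof of Theorem \ref{thm:local} continues with $\theta=\frac12,\frac34,1$ and gives the $H^2$-regularity.

Conversely, let $V_0=V$, and write $S=S_k$. For $v\in V$ we have $Sv=K_kv+\nabla q$, where $\nabla q\in H^1_0$. So $q$ is constant on each component of $\partial\Ocal$. A harmonic polynomial $\phi$ has zero flux through each of these closed surfaces. Therefore
\[
(v,S^T\nabla\phi)=(\nabla q,\nabla\phi)=\int_{\partial\Ocal}q\,\partial_\nu\phi\,dS=0.
\]
As $v\in V$ is arbitrary, $S^T\nabla\phi$ is curl free.

For $\phi=x_i$ this says that $\partial_lS_{ij}=\partial_jS_{il}$. For $\phi=\frac12x\cdot Qx$, with $Q$ symmetric and trace free, it then says that $S^TQ=QS$. Two diagonal entries of a diagonal trace free $Q$ can be prescribed freely, so $S(x)$ is diagonal. This holds in every orthonormal basis, hence $S(x)=\alpha(x)\,\mathrm{Id}$. The first relation with $i=j\ne l$ shows that $\alpha$ is constant.

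Finally, $S_k$ is trace free in both models, so the condition reads $S_k=0$. For stochastic Lie transport, this is Killing's equation $Db_k+(Db_k)^T=0$. For transport noise, it says that $b_k$ is constant, and a constant field tangent to $\partial\Ocal$ is zero.
\end{proof}

\end{document}
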